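\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Cs}{\mbox{${\rm C}^*$}}
\newcommand{\LL}{{\cal L}}
\newcommand{\KK}{{\cal K}}
\newcommand{\CC}{{\cal C}}
\newcommand{\oa}{\otimes_\alpha}
\newcommand{\og}{\otimes_\gamma}
\newcommand{\omin}{\otimes_{\min}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\id}{{\rm id}}

\newtheorem{lemme}{LEMMA}[section]
\newtheorem{defi}[lemme]{DEFINITION}
\newtheorem{prop}[lemme]{PROPOSITION}
\newtheorem{theo}[lemme]{THEOREM}
\newtheorem{cor}[lemme]{COROLLARY}
\newenvironment{proof}{\noindent{\bf Proof: }}{ $\Box$\par\medskip}

\title{Associative tensor products of \Cs-algebras\\ and of $C(X)$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the minimal and the maximal tensor products are the only
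associative functorial tensor products of \Cs-algebras. We then determine all the
associative tensor products over $C(X)$: if the compact space $X$ has no isolated
point, the maximal one is the only one. On the category of unital \Cs-algebras,
however, there is a third associative tensor product.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Every \Cs-norm on the algebraic tensor product $A\odot B$ of two \Cs-algebras lies
between the spatial norm (M.~Takesaki, \cite{ta}) and the maximal norm. Both are
functorial and associative. Functoriality is far from characterizing them:
E.~Kirchberg considered general tensor product functors in \cite{kicm}, and
N.~Ozawa and G.~Pisier constructed a continuum of these in \cite{op}.

E.~Blanchard carried Takesaki's theorem over to $C(X)$-algebras in \cite{bla}. He
obtained a minimal and a maximal tensor product over $C(X)$, and he proved that
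the second one is associative. Using an example of Kirchberg and S.~Wassermann
(\cite{kw}), he showed that the first one is not associative when
$X=\N\cup\{\infty\}$. This raises the question of which tensor products are
associative. To our knowledge, the answer was not known even when $X$ is a point.

\vskip12pt
We work either in the category of all \Cs-algebras or in that of separable
\Cs-algebras. In both, the morphisms are all the $*$-homomorphisms.

\begin{defi}\label{def}
A tensor product $\alpha$ assigns to each pair $(A,B)$ a \Cs-norm $\|\;\|_\alpha$
on $A\odot B$, with completion $A\oa B$, in such a way that $\varphi\otimes\psi$
is contractive for all morphisms $\varphi:A\to A'$ and $\psi:B\to B'$.

It is associative if $(A\oa B)\oa C$ and $A\oa(B\oa C)$ always induce the same
norm on $A\odot B\odot C$.
\end{defi}

We do not require symmetry, continuity under inductive limits, or compatibility
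with ideals or with completely positive maps. Our main result is the following.

\begin{theo}\label{main}
In each of these two categories, $\omin$ and $\omax$ are the only associative
tensor products.
\end{theo}

We first show that a single pair of algebras on which $\alpha$ is not spatial
forces $\alpha$ to be compatible with quotients (section \ref{quot}). We then
spread a representation of a free group over two tensor factors and move the
brackets; this shows that $\alpha$ is maximal (section \ref{which}). The separable
case uses only classical facts. The non-separable case also uses a theorem of
Kirchberg and the negative solution of the Connes embedding problem.

In section \ref{CX}, we deduce that the associative tensor products over $C(X)$
are in bijection with the sets of isolated points of $X$. In section \ref{unital},
we show that theorem \ref{main} fails if one only allows unital algebras: they
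carry a symmetric associative tensor product which is neither minimal nor maximal.

\section{Preliminaries}

We use the following standard facts without comment (see \cite{bo}, chapters 1
and 3). We write $\LL(H)$ for the algebra of bounded operators on $H$.

Every \Cs-norm on $A\odot B$ is a cross norm, and there is only one when $A$ is
commutative, a matrix algebra or the algebra of compact operators. If $P$ is any
\Cs-completion of $A\odot B$, the multiplier algebras $M(A)$ and $M(B)$ map
canonically to $M(P)$, with commuting ranges. The spatial tensor product preserves
inclusions and completely positive contractions. If a family of morphisms
$\varphi_i$ defined on $A$ has trivial common kernel, so does the family of the
$\varphi_i\otimes\id$ on $A\omin C$. Every ideal $I$ of a separable \Cs-algebra $Q$
has a quasi-central approximate unit: positive contractions $h_n\in I$ with
$\|i(1-h_n)\|\to0$ for $i\in I$ and $\|[h_n,x]\|\to0$ for $x\in Q$.

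\vskip12pt
If $\pi$ and $\sigma$ are commuting representations of $A$ and $B$, we denote by
$\pi\times\sigma$ the representation $a\otimes b\mapsto\pi(a)\sigma(b)$. A
representation of $A\odot B$ is called {\it $\alpha$-continuous} if it extends to
$A\oa B$, that is, if it is contractive for $\|\;\|_\alpha$. This property passes
to subrepresentations, direct sums and pointwise strong limits.

Since $\|\;\|_\alpha\geq\|\;\|_{\min}$, an associative tensor product $\alpha$
comes with canonical morphisms
\begin{equation}\label{amp}
A\oa(B\oa C)\to(A\oa B)\omin C,\qquad (A\oa B)\oa C\to A\omin(B\oa C).
\end{equation}

Given a discrete group $F$, let $u_g$ be the canonical unitaries of $C^*(F)$. Let
$\lambda$ and $r$ be the left and right regular representations, so that
$\lambda_gr_g\delta_1=\delta_1$. If $v$ is a unitary representation of $F$ on $H$,
the unitary $W(\xi\otimes\delta_s)=v_s\xi\otimes\delta_s$ of $H\otimes\ell^2(F)$
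satisfies Fell's absorption formula
\begin{equation}\label{fell}
W(1\otimes\lambda_g)W^*=v_g\otimes\lambda_g .
\end{equation}

\begin{lemme}\label{was} (\cite{wa})
If $F$ is a free group, the representation $\lambda\times r$ of
$C^*(F)\odot C^*(F)$ is continuous for the spatial norm.
\end{lemme}
\begin{proof}
The group $F$ is residually finite. Hence the state defined by the cyclic vector
$\delta_1$ is a pointwise limit of the analogous states for the finite quotients
of $F$. These factor through tensor products of finite dimensional algebras.
\end{proof}

\section{Passing to quotients}\label{quot}

In this section, $\alpha$ is an associative tensor product.

\begin{defi}\label{pass}
Consider unital \Cs-algebras $A$ and $Q$, a surjective morphism $q:Q\to D$ with
kernel $I$, and commuting unital representations $\pi$ of $A$ and $\sigma$ of $D$
on a Hilbert space $H$.

We say that $\alpha$ passes to quotients on the right if, for all such data, the
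$\alpha$-continuity of $\pi\times\sigma q$ on $A\odot Q$ implies that of
$\pi\times\sigma$ on $A\odot D$. Passing to quotients on the left is defined
symmetrically.
\end{defi}

\subsection{Two lemmas}

The first lemma reduces the problem to the construction of a morphism defined on
the cone over $D$.

\begin{lemme}\label{cone}
With the data of definition \ref{pass}, suppose given an algebra $P$ of the
category, a morphism $Q\to M(P)$, a positive contraction $y\in P$, a
representation $\Lambda$ of $P$ on a Hilbert space $H\otimes H'$ and an operator
$c\in\LL(H')$ of norm one, such that
\begin{enumerate}
\item[(i)] $y$ commutes with $Q$ and $Iy=0$;
\item[(ii)] $\Lambda(xy)=\sigma q(x)\otimes c$ for all $x\in Q$;
\item[(iii)] $a\otimes p\mapsto(\pi(a)\otimes1)\Lambda(p)$ extends to a
representation of $A\oa P$.
\end{enumerate}
Then $\pi\times\sigma$ is $\alpha$-continuous.
\end{lemme}
\begin{proof}
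By (i), the formula $\psi(q(x)\otimes f)=xf(y)$ defines a morphism
$\psi:D\otimes C_0(0,1]\to P$. Composing $\id\otimes\psi$ with the representation
in (iii), we get a representation of
$$A\oa(D\otimes C_0(0,1])=(A\oa D)\otimes C_0(0,1].$$
Let $\iota$ be the identity function of $(0,1]$ and let $t\in A\odot D$. By (ii),
this representation sends $t\otimes\iota$ to $(\pi\times\sigma)(t)\otimes c$.
Hence $\|(\pi\times\sigma)(t)\|\leq\|t\|_\alpha$.
\end{proof}

The second lemma provides a non-spatial representation which can be amplified by
a given algebra $T$. Note that (\ref{amp}) would only give property (b) with
$T\oa E$ in place of $T\omin E$.

\begin{lemme}\label{pair}
Assume that $\alpha$ is not spatial on some pair of separable algebras. Let
$H=\ell^2(\N)$ and let $T\subset\LL(H)$ be a separable unital \Cs-subalgebra. There
exist separable \Cs-algebras $E$, $G$ and a representation $\rho$ of $E\odot G$ on
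a Hilbert space $H'$ such that
\begin{enumerate}
\item[(a)] $\rho$ is not continuous for the spatial norm;
\item[(b)] $\id_T\otimes\rho$ extends to a representation $\widehat\rho$ of
$(T\omin E)\oa G$ on $H\otimes H'$.
\end{enumerate}
\end{lemme}
\begin{proof}
Fix separable algebras $A_0$, $B_0$ such that $\alpha$ is not spatial on
$A_0\odot B_0$. Let $p_n$ be the projection onto the span of the first $n$ basis
vectors $\delta_1,\ldots,\delta_n$ of $H$. Choose unitaries
$W_n:H\otimes H\to\C^{n+1}\otimes H$ such that
$W_n(\delta_i\otimes\xi)=\delta_i\otimes\xi$ for $i\leq n$ and $\xi\in H$; this is
possible since $(1-p_n)H\otimes H\simeq H$. Conjugation by $W_n$ is a morphism
$\theta_n:T\omin T\to M_{n+1}(\LL(H))$, and the upper left $n\times n$ corner of
$\theta_n(x\otimes x')$ is $p_nxp_n\otimes x'$.

Let $Y\subset\LL(H)$ be the separable \Cs-algebra generated by $T$ and by the
matrix entries of the elements of $\theta_n(T\omin T)$, $n\geq1$. We distinguish
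two cases.

\vskip6pt
Suppose first that $Y\oa A_0$ induces the spatial norm on $T\odot A_0$. Then there
is a morphism $T\omin A_0\to Y\oa A_0$, and (\ref{amp}) gives morphisms
$$(T\omin A_0)\oa B_0\to(Y\oa A_0)\oa B_0\to Y\omin(A_0\oa B_0).$$
We take $E=A_0$, $G=B_0$ and for $\rho$ a faithful representation of $A_0\oa B_0$.

\vskip6pt
In the opposite case, we take $E=T$, $G=A_0$ and for $\rho$ the restriction to
$T\odot A_0$ of a faithful representation of $Y\oa A_0$. Then (a) holds. By
associativity, $\theta_n\otimes\id$ is a morphism
$$(T\omin T)\oa A_0\to M_{n+1}(Y)\oa A_0=M_{n+1}(Y\oa A_0).$$
Taking the upper left corner, we get for every $t\in T\odot T\odot A_0$
$$\|(p_n\otimes1)\,(\id\otimes\rho)(t)\,(p_n\otimes1)\|
\leq\|t\|_{(T\omin T)\oa A_0}.$$
Letting $n$ tend to infinity proves (b).
\end{proof}

\subsection{The separable case}

The use of quasi-central approximate units to produce morphisms from a cone or a
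suspension goes back to \cite{ch} and \cite{k93}. Such morphisms are defined modulo
an ideal of error terms. Here we arrange for this ideal to be annihilated by an
element which vanishes in the spatial tensor product.

\begin{prop}\label{sep}
Let $\alpha$ be an associative tensor product of separable \Cs-algebras. If
$\oa\neq\omin$, then $\alpha$ passes to quotients on the right.
\end{prop}
\begin{proof}
Take the data of definition \ref{pass} and assume that $\pi\times\sigma q$ is
$\alpha$-continuous. Decomposing into cyclic representations and amplifying, we
may assume that $H=\ell^2(\N)$. Let $T$ be the \Cs-algebra generated by $\pi(A)$
and $\sigma(D)$, and let $E$, $G$, $\rho$, $\widehat\rho$ be given by lemma
\ref{pair}.

The representation $\rho$ does not vanish on the kernel of
$E\omax G\to E\omin G$. By functional calculus, this kernel contains a positive
element $e$ such that
$$\|e\|=\|\rho(e)\|=1 .$$
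We shall check the hypotheses of lemma \ref{cone} with $c=\rho(e)$.

\vskip12pt\noindent
{\it a) The algebra $P$.} Represent $E$ faithfully on a separable Hilbert space
$H_0$. Let $\KK$ be the algebra of compact operators on $H_0$, and set
$$E_1=E+\KK+\C1\subset\LL(H_0),\qquad R=Q\oa E_1 .$$
Choose quasi-central approximate units $(h_n)$ of $I$ in $Q$ and $(k_n)$ of $\KK$
in $E_1$.

We regard $Q=Q\otimes1$ and $E=1\otimes E$ as commuting algebras of constant
sequences in $\ell^\infty(R)$. Let $J\subset\ell^\infty(R)$ be the ideal of
sequences which tend to zero and take their values in the closure of $Q\odot\KK$.
Consider the positive contraction
$$z=\bigl((1-h_n)\otimes k_n\bigr)_n\in\ell^\infty(R).$$
By the choice of $(h_n)$ and $(k_n)$,
\begin{equation}\label{z}
[z,Q]\subset J,\qquad[z,E]\subset J,\qquad Iz\subset J .
\end{equation}
Let $N$ be the separable \Cs-algebra generated by $Q$, $E$, $J$ and $z$, let $B$ be
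the closed ideal of $N$ generated by $E$, and set $P=B\oa G$. The algebras $N$ and
$G$ map to $M(P)$ with commuting ranges; we omit these maps from the notation.

\vskip12pt\noindent
{\it b) The element $y$.} Denote by $t\mapsto\bar t$ the morphism
$E\omax G\to P$. We claim that
\begin{equation}\label{Je}
J\bar e=0 .
\end{equation}
For $k\in\KK$, let $k^{(n)}\in J$ be the sequence whose $n$-th term is $1\otimes k$
and whose other terms are zero. The morphism $j_n:\KK\odot G\to M(P)$,
$k\otimes g\mapsto k^{(n)}g$, is contractive for the spatial norm. Hence, for
$t\in E\odot G$,
$$\|k^{(n)}\bar t\,\|=\|j_n((k\otimes1)t)\|\leq\|k\|\,\|t\|_{\min}.$$
Letting $t$ tend to $e$ in $E\omax G$, we get $k^{(n)}\bar e=0$. The products
$xk^{(n)}$ with $x\in Q$ span a dense subspace of $J$, and (\ref{Je}) follows.

By (\ref{z}), the commutator $[z,\bar e]$ lies in the closed span of $GJ$ in
$M(P)$, so that $[z,\bar e]\bar e=0$. Thus $z\bar e^2=\bar ez\bar e$ is
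self-adjoint. This means that $z$ commutes with $\bar e^2$, and hence with
$\bar e$. Therefore $y=z\bar e$ is a positive contraction of $P$. As $Q$ commutes
with $\bar e$, formulas (\ref{z}) and (\ref{Je}) give
$$[x,y]=[x,z]\bar e=0\quad(x\in Q),\qquad Iy=Iz\bar e=0 .$$
This is condition (i).

\vskip12pt\noindent
{\it c) The representation $\Lambda$.} Let $\kappa$ be the representation
$\sigma q\otimes\id$ of $R$ on $H\otimes H_0$. For $b=(b_n)\in N$, set
$\kappa_n(b)=\kappa(b_n)$. We have $\kappa_n(z)=1\otimes k_n$, which tends strongly
to $1$, and $\kappa_n$ tends to zero pointwise on $J$. Hence $\kappa_n$ converges
pointwise $*$-strongly to a representation $\kappa_\infty$ of $N$, with
$$\kappa_\infty(x)=\sigma q(x)\otimes1\ \ (x\in Q),\quad
\kappa_\infty(w)=1\otimes w\ \ (w\in E),\quad
\kappa_\infty(z)=1,\quad\kappa_\infty(J)=0 .$$
In particular $\kappa_\infty(B)\subset T\omin E$. Define
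$\Lambda=\widehat\rho\circ(\kappa_\infty\otimes\id_G)$ on $P$. The above formulas
give $\Lambda(xz\bar t\,)=\sigma q(x)\otimes\rho(t)$ for $x\in Q$ and
$t\in E\odot G$. Condition (ii) follows by continuity.

Since $\pi\times\sigma q$ is $\alpha$-continuous, (\ref{amp}) shows that
$(\pi\otimes1)\times\kappa$ is $\alpha$-continuous on $A\odot R$. By
functoriality, the representations $(\pi\otimes1)\times\kappa_n$ of $A\odot B$ are
$\alpha$-continuous, and so is their limit $(\pi\otimes1)\times\kappa_\infty$. This
limit therefore defines a morphism $\theta:A\oa B\to T\omin E$. Now
$\widehat\rho\circ(\theta\otimes\id_G)$ is a representation of
$$(A\oa B)\oa G=A\oa P$$
which sends $a\otimes p$ to $(\pi(a)\otimes1)\Lambda(p)$. This is condition (iii).
\end{proof}

\section{Which tensor products are associative?}\label{which}

\begin{prop}\label{max}
In either category, an associative tensor product $\alpha$ which passes to
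quotients on both sides is the maximal tensor product.
\end{prop}
\begin{proof}
Let $\pi$ and $\sigma$ be commuting unital representations on $H$ of unital
algebras $A$ and $D$, and let $T$ be the \Cs-algebra generated by their ranges.
Choose a free group $F$, countable in the separable case, and a surjective
morphism $q:C^*(F)\to D$. Set $v_g=\sigma q(u_g)$.

By lemma \ref{was}, the representation
$x\otimes u_g\otimes u_s\mapsto x\otimes\lambda_gr_s$ of
$(T\omin C^*(F))\odot C^*(F)$ is continuous for the spatial norm, and hence
$\alpha$-continuous. Passing to the quotient on the left, we get a representation
$$(T\omin C^*_r(F))\oa C^*(F)\to\LL(H\otimes\ell^2(F)).$$
The unitary $W$ of (\ref{fell}) commutes with $\pi(A)\otimes1$. Hence
$a\otimes\lambda_g\mapsto\pi(a)v_g\otimes\lambda_g$ is continuous for the spatial
norm, and it defines a morphism $A\oa C^*_r(F)\to T\omin C^*_r(F)$. By composition
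and associativity, we obtain a representation
$$A\oa(C^*_r(F)\oa C^*(F))\to\LL(H\otimes\ell^2(F)),\qquad
a\otimes\lambda_g\otimes u_s\mapsto\pi(a)v_g\otimes\lambda_gr_s .$$
Now $u_g\mapsto\lambda_g\otimes u_g$ defines a morphism
$C^*(F)\to C^*_r(F)\oa C^*(F)$. Consequently
$a\otimes u_g\mapsto\pi(a)v_g\otimes\lambda_gr_g$ is $\alpha$-continuous on
$A\odot C^*(F)$. Its restriction to the invariant subspace $H\otimes\delta_1$ is
$\pi\times\sigma q$. Passing to the quotient on the right, we see that
$\pi\times\sigma$ is $\alpha$-continuous. Thus $\alpha$ is maximal on unital
algebras.

For arbitrary $A$ and $D$, with unitizations $A^+$ and $D^+$, functoriality gives
$$\|t\|_{A\oa D}\geq\|t\|_{A^+\omax D^+}=\|t\|_{A\omax D}$$
for all $t\in A\odot D$.
\end{proof}

For non-separable algebras, the sequences in the proof of proposition \ref{sep}
are no longer available. We use instead two results on the full \Cs-algebra $\CC$
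of the free group on countably many generators:
\begin{enumerate}
\item[(K)] $\LL(H)\omax\CC=\LL(H)\omin\CC$ for every Hilbert space $H$
(\cite{k94});
\item[(M)] $\CC\omax\CC\neq\CC\omin\CC$ (\cite{mip}, combined with \cite{k93}).
\end{enumerate}

\begin{prop}\label{nonsep}
Let $\alpha$ be an associative tensor product on the category of all
\Cs-algebras. If $\CC\oa\CC=\CC\omax\CC$, then $\alpha$ passes to quotients on the
right.
\end{prop}
\begin{proof}
Take the data of definition \ref{pass} and assume that $\pi\times\sigma q$ is
$\alpha$-continuous. By (M), the kernel of $\CC\omax\CC\to\CC\omin\CC$ contains a
positive element $e$ of norm one. Embed $\CC$ unitally in some $\LL(H_0)$, and let
$B$ be the closure of the $*$-subalgebra
$$Q\odot\CC+I\odot\LL(H_0)\subset Q\oa\LL(H_0).$$
Let $y$ be the image of $e$ in $P=B\oa\CC$. It commutes with $Q$. By (K), the
morphism $I\odot\LL(H_0)\odot\CC\to P$ extends to $I\omax(\LL(H_0)\omin\CC)$. In
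this algebra $i\otimes e=0$ for all $i\in I$, and so $Iy=0$.

By (\ref{amp}), $(\pi\times\sigma q)\otimes\id$ is a representation of
$A\oa(Q\oa\LL(H_0))$. It vanishes on $A\odot I\odot\LL(H_0)$. It therefore induces
a morphism from $A\oa B$ to $\LL(H)\omin\CC$, which equals $\LL(H)\oa\CC$ by (K).
Using (\ref{amp}) again, we get
$$A\oa P=(A\oa B)\oa\CC\to(\LL(H)\oa\CC)\oa\CC\to\LL(H)\omin(\CC\omax\CC).$$
This morphism sends $a\otimes1$ to $\pi(a)\otimes1$, and $1\otimes xy$ to
$\sigma q(x)\otimes e$ for $x\in Q$. Once $\CC\omax\CC$ is faithfully represented,
lemma \ref{cone} applies with $c=e$.
\end{proof}

\noindent{\bf Proof of theorem \ref{main}: }
The tensor products $\omin$ and $\omax$ are associative. Let $\alpha$ be an
associative tensor product other than $\omin$. The flipped tensor product
$(A,B)\mapsto B\oa A$ is also associative and different from $\omin$.

In the separable category, proposition \ref{sep} applies to both. So $\alpha$
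passes to quotients on both sides, and it is maximal by proposition \ref{max}.

In the category of all \Cs-algebras, choose $t\in A\odot B$ with
$\|t\|_\alpha>\|t\|_{\min}$. By functoriality, this inequality persists when $A$
and $B$ are replaced by separable subalgebras whose algebraic tensor product
contains $t$. By the previous case, $\alpha$ is maximal on separable algebras.
Proposition \ref{nonsep} therefore applies to $\alpha$ and to its flip, and we
conclude by proposition \ref{max}. $\Box$

\vskip12pt\noindent{\sl Remarks:} {\bf 1.} Any natural isomorphism
$(A\oa B)\oa C\simeq A\oa(B\oa C)$ is the canonical one. Indeed, it is the identity
for $A=B=C=\C$, and hence for $A=B=C=C_0(0,1]$ by naturality with respect to
evaluations. Every positive contraction is the image of $\iota$ under a morphism,
and the claim follows. So theorem \ref{main} covers every monoidal structure whose
underlying functor is a tensor product.

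\vskip12pt\noindent{\bf 2.} One inequality between the two bracketings is not
enough. For $A\subset\LL(H)$, let $A\oa B$ be the closure of $A\odot B$ in
$\LL(H)\omax B$. By Arveson's extension theorem, this is a tensor product which
preserves inclusions in the first variable. It is not spatial, since
$\LL(\ell^2)$ is not nuclear. It is not maximal, since $\omax$ does not preserve
inclusions. Yet $(A\oa B)\oa C$ embeds in $(\LL(H)\omax B)\oa C$, which is a
quotient of $\LL(H)\omax(B\oa C)$. So there is always a canonical morphism
$A\oa(B\oa C)\to(A\oa B)\oa C$.

\section{Associative tensor products over $C(X)$}\label{CX}

Let $X$ be a compact Hausdorff space. A $C(X)$-algebra is a \Cs-algebra $A$
together with a unital morphism from $C(X)$ to the center of $M(A)$. Its fibre
$A_x$ is its quotient by the ideal generated by the functions vanishing at $x$. For
$a\in A$, the function $x\mapsto\|a_x\|$ is upper semi-continuous and its supremum
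is $\|a\|$ (\cite{bla}, section 1). As in \cite{bla}, let ${\cal J}(A,B)$ be the
set of those $t\in A\odot B$ whose image $t_x\in A_x\odot B_x$ is zero for all $x$.

We work either with all $C(X)$-algebras or, if $X$ is metrizable, with the
separable ones.

\begin{defi}
A tensor product over $C(X)$ assigns to each pair of $C(X)$-algebras a
\Cs-semi-norm on $A\odot B$ with kernel ${\cal J}(A,B)$, functorially for
$C(X)$-linear morphisms. The Hausdorff completion $A\oa B$ is again a
$C(X)$-algebra. Associativity means that the two bracketings induce the same
semi-norm on $A\odot B\odot C$.
\end{defi}

Every subset $S$ of $X$ defines a tensor product over $C(X)$ by the formula
$$\|t\|_S=\max\Bigl(\,\sup_{x\in S}\|t_x\|_{\min},\
\sup_{x\notin S}\|t_x\|_{\max}\Bigr).$$
The maximal and minimal tensor products of \cite{bla} correspond to $S=\emptyset$
and $S=X$.

\begin{theo}\label{overX}
The map $S\mapsto\|\;\|_S$ is a bijection from the sets of isolated points of $X$
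onto the associative tensor products over $C(X)$.
\end{theo}
\begin{proof}
Let $S$ consist of isolated points. For $x\in S$, cutting by the characteristic
function of $\{x\}$ gives $(A\otimes_SB)_x=A_x\omin B_x$. For $x\notin S$, the
fibre $(A\otimes_SB)_x$ is a quotient of $A_x\omax B_x$ which maps canonically onto
it, so the two are equal. Both bracketings of a triple product thus have the same
fibres, and $\otimes_S$ is associative. The same description of the fibres shows
that $\otimes_S$ determines $S$.

\vskip12pt
Conversely, let $\alpha$ be associative and let $x\in X$. Every \Cs-algebra becomes
a $C(X)$-algebra if $f\in C(X)$ acts by the scalar $f(x)$. On these algebras,
$\alpha$ restricts to an associative tensor product $\alpha_x$ in the sense of
definition \ref{def}. By theorem \ref{main}, $\alpha_x$ is spatial or maximal. Let
$S$ be the set of points where it is spatial.

Denote by $\C_x$ the algebra $\C$ placed at $x$ in this way. For any
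$C(X)$-algebra $Y$, the quotient $(Y\odot\C_x)/{\cal J}(Y,\C_x)$ is the \Cs-algebra
$Y_x$, so that $Y\oa\C_x=Y_x=\C_x\oa Y$. By associativity,
$$(A\oa B)_x=A\oa B_x=A\oa(\C_x\oa B_x)=A_x\otimes_{\alpha_x}B_x .$$
Hence $\|\;\|_\alpha=\|\;\|_S$, and for every $t\in A\odot B$,
\begin{equation}\label{usc}
x\mapsto\|t_x\|_{\alpha_x}\mbox{ is upper semi-continuous.}
\end{equation}
Applying (\ref{usc}) to constant fields, and to a constant tensor whose spatial and
maximal norms differ, we see that $S$ is open.

\vskip12pt
Suppose that some point of $S$ is not isolated. Then $S$ contains an infinite
compact set, and hence a sequence $(x_n)$ with a cluster point $x\in S$ distinct
from all the $x_n$. Following an idea of \cite{kw}, we contradict (\ref{usc}) by
means of a failure of exactness.

Let $F$ be the free group on two generators, $Q=C^*(F)$ and $I$ the kernel of
$Q\to C^*_r(F)$. Set $t=\sum u_g\otimes u_g\in Q\odot Q$, where $g$ runs over the
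generators and their inverses. The representation $\lambda\times r$ vanishes on
$I\odot Q$ and $(\lambda\times r)(t)\delta_1=4\delta_1$. By lemma \ref{was}, every
element of $t+I\odot Q$ has spatial norm at least $4$. On the other hand, by
(\ref{fell}), the image of $t$ in $C^*_r(F)\omin Q$ has norm $\|\sum\lambda_g\|$.
This is less than $4$ because $F$ is not amenable.

Let $(h_n)$ be an approximate unit of $I$, and consider the completely positive
contraction
$$\beta:Q\to\ell^\infty(Q),\qquad\beta(a)=\bigl((1-h_n)a(1-h_n)\bigr)_n .$$
Let $f\in C(X)$ act on $\ell^\infty(Q)$ by multiplication by $(f(x_n))_n$. Let $A$
be the $C(X)$-subalgebra generated by $\beta(Q)$ and $c_0(Q)$, and set
$s=(\beta\otimes\id)(t)\in A\odot C(X,Q)$.

The $n$-th coordinate map $A\to Q$ factors through $A_{x_n}$ and sends $s$ into
$t+I\odot Q$. Hence $\|s_{x_n}\|_{\min}\geq4$. Since $x\neq x_n$ for all $n$, the
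ideal $c_0(Q)$, which contains $\beta(I)$, has zero image in $A_x$. So $\beta$
induces a completely positive contraction $C^*_r(F)\to A_x$, and
$\|s_x\|_{\min}<4$. This contradicts (\ref{usc}).
\end{proof}

\begin{cor}
If $X$ has no isolated point, the maximal tensor product is the only associative
tensor product over $C(X)$. For any $X$, the minimal tensor product over $C(X)$ is
associative if and only if $X$ is finite.
\end{cor}

\section{A third tensor product of unital algebras}\label{unital}

Definition \ref{def} also makes sense for the category of unital \Cs-algebras and
unital morphisms. The proof of lemma \ref{cone} does not apply there, since it uses
associativity with $C_0(0,1]$. We now show that the conclusion of theorem
\ref{main} fails as well.

\begin{defi}
A morphism $\varphi:Y\to Z$ of unital \Cs-algebras retains projections if, for
every unital \Cs-algebra $C$, the kernel of
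$\varphi\otimes\id:Y\omin C\to Z\omin C$ contains no non-zero projection.

Given unital \Cs-algebras $A_1,\ldots,A_n$, a \Cs-norm on
$A_1\odot\cdots\odot A_n$ is called good if the canonical morphism from its
completion onto $A_1\omin\cdots\omin A_n$ retains projections.
\end{defi}

The class of morphisms which retain projections is stable under composition, under
restriction to unital subalgebras and under $\varphi\mapsto\varphi\omin\id$. If it
contains a composition $\psi\circ\varphi$, then it contains $\varphi$.

The spatial norm is good. The supremum of a family of good norms is good as well.
Indeed, let $Y$ be the completion for the supremum and let $Y_i$ be the completions
for the given norms. A projection of $Y\omin C$ which vanishes in the spatial
product vanishes in each $Y_i\omin C$, and so it is zero. There is therefore a
largest good norm. On $A\odot B$, we denote it by $\|\;\|_\gamma$.

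\begin{theo}\label{third}
The norms $\|\;\|_\gamma$ define a symmetric associative tensor product of unital
\Cs-algebras. It differs from $\omin$ and from $\omax$, even on separable algebras.
\end{theo}
\begin{proof}
Symmetry is clear. Given unital morphisms $\varphi:A\to A'$ and $\psi:B\to B'$, let
$Y$ be the completion of $A\odot B$ for the norm
$\max(\|t\|_{\min},\|(\varphi\otimes\psi)(t)\|_\gamma)$. Suppose that a projection
$p\in Y\omin C$ vanishes in $A\omin B\omin C$. Its image in $(A'\og B')\omin C$
vanishes in $A'\omin B'\omin C$, and so it is zero. Hence $p=0$. The norm of $Y$ is
thus good, which proves functoriality.

\vskip12pt
Now let $Y$ be the completion of $A\odot B\odot C$ for its largest good norm. By
symmetry, associativity will follow if we prove that $Y=(A\og B)\og C$. Both
morphisms
$$(A\og B)\og C\to(A\og B)\omin C\to A\omin B\omin C$$
retain projections. So the norm of $(A\og B)\og C$ is good, and there is a
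canonical morphism $Y\to(A\og B)\og C$.

The norm induced by $Y$ on $A\odot B\odot1$ is good, so there is a morphism
$A\og B\to Y$. Its range commutes with $C$. Hence $Y$ is a \Cs-completion of
$(A\og B)\odot C$. The morphism $Y\to(A\og B)\omin C$ retains projections, because
its composition with the map onto $A\omin B\omin C$ does. The norm of $Y$ is
therefore a good norm on $(A\og B)\odot C$, and it is dominated by that of
$(A\og B)\og C$. This gives the desired equality.

\vskip12pt
Let $\Gamma=SL_3(\mathbb Z)$. As $\Gamma$ has property (T), there is a projection
in $C^*(\Gamma)$ which acts in each representation as the projection onto the
invariant vectors (\cite{bo}, chapter 17). As in \cite{sk}, consider its image $p$
in $C^*_r(\Gamma)\omax C^*_r(\Gamma)$ under $u_g\mapsto\lambda_g\otimes\lambda_g$.
Then $p\neq0$, since the operators $\lambda_gr_g$ fix $\delta_1$. But $p$ vanishes
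in the spatial product, since $\lambda\otimes\lambda$ has no non-zero invariant
vector. The maximal norm is thus not good, and $\og\neq\omax$.

\vskip12pt
Finally, take separable unital algebras $E$, $B$ and $t\in E\odot B$ with
$\|t\|_{\min}<\|t\|_{\max}$. Set
$$A=\{f\in C([0,1],E)\mid f(0)\in\C1\}.$$
The element $\iota\otimes t$ of $A\odot B$ shows that $A\omax B\neq A\omin B$. We
claim that the maximal norm on $A\odot B$ is good, so that $\og\neq\omin$.

Define endomorphisms of $A$ by $\varphi_s(f)(s')=f(ss')$ for $0\leq s\leq1$. Let
$p\in(A\omax B)\omin C$ be a projection which vanishes in the spatial product. The
projections $p_s=(\varphi_s\otimes\id\otimes\id)(p)$ vanish there too, and they
depend continuously on $s$. But $p_0$ lies in $1\otimes B\omin C$, which embeds in
the spatial product. Hence $p_0=0$, and so $p=p_1=0$.
\end{proof}

The conclusion of theorem \ref{main} is restored if one asks for compatibility
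with completely positive maps.

\begin{cor}
Let $\alpha$ be an associative tensor product of unital, or of separable unital,
\Cs-algebras. If $\varphi\otimes\psi$ is contractive for all unital completely
positive maps $\varphi$ and $\psi$, then $\oa$ is $\omin$ or $\omax$.
\end{cor}
\begin{proof}
Let $A^+$ be obtained by adjoining a new unit to $A$, whether or not $A$ is unital.
Define $A\otimes_\beta B$ as the closure of $A\odot B$ in $A^+\oa B^+$. This is a
tensor product in the sense of definition \ref{def}. If $A$ is unital, then
$A^+=A\oplus\C$. The projection $A^+\to A$ and the unital completely positive map
$a\mapsto(a,\omega(a))$, where $\omega$ is a state, show that $\beta=\alpha$ on
unital algebras.

The algebra $Y=A^+\oa B^+$ has a character $\chi$ which vanishes on its ideal
$J=A\otimes_\beta B$. If $(h_i)$ is an approximate unit of $J$, the maps
$$Y\to J^+,\qquad y\mapsto h_iyh_i+\chi(y)(1-h_i^2)$$
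are unital, completely positive and converge pointwise to the identity on $J$.
Hence $J^+\oa C^+$ and $Y\oa C^+$ induce the same norm on $J\odot C$. The norm of
$(A\otimes_\beta B)\otimes_\beta C$ is therefore induced by $A^+\oa B^+\oa C^+$, and
the same holds for the other bracketing. So $\beta$ is associative and theorem
\ref{main} applies.
\end{proof}

\noindent{\sl Remark:} We do not know whether $\omin$, $\og$ and $\omax$ are the
only associative tensor products of unital \Cs-algebras.

\end{document}
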